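\documentclass[11pt]{amsart}
\usepackage{parskip}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\ee}{\mathbf e}
\newcommand{\ff}{\mathbf f}
\newcommand{\vv}{\mathbf v}
\newcommand{\xx}{\mathbf x}
\newcommand{\zz}{\mathbf z}

\title{Products of $k$ primes below the square-root barrier, for every modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11N13; Secondary 11N25, 60B20}
\begin{document}
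\begin{abstract}
Let $q$ be any large modulus and let $10^4\le k\le(\log q)^{1/1000}$. We show that every reduced class mod $q$ contains a product of exactly $k$ primes that is at most $q^2/(\log q)^{k/26}$. The usual argument from GRH stops just above $q^2$. The result follows from an asymptotic formula for products of arbitrary sets in a single progression whose modulus exceeds the square root of the size of the products. We reduce that formula to two-point correlations twisted by Dirichlet characters, and bound those with the matrix Chernoff inequality.
\end{abstract}
\maketitle

\section{Introduction}

Granville \cite{Gr} used the absence of Siegel zeros to find products of three primes in each reduced class mod $q$, and from them a prime below $q^{138}$. The Riemann hypothesis for Dirichlet $L$-functions (GRH), a proof of which has now been announced (see \cite{Ba}), gives a prime below $(\phi(q)\log q)^2$ \cite{LLS}. There the method stops. A progression has about $x/q$ terms up to $x$, while the character sums have size $\sqrt x$, so nothing is learned for $x<q^2$. One can pass this \emph{square-root barrier} on average over $q$ \cite{BFI}. Here we pass it for every modulus and every reduced class, for integers with a prescribed number of prime factors.

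\subsection{Linnik's theorem for products of $k$ primes}

\begin{theorem}\label{thm:main}
Let $q$ be sufficiently large, let $(a,q)=1$, and let $10^4\le k\le(\log q)^{1/1000}$. There is an integer $n\equiv a\pmod q$ which is a product of exactly $k$ distinct primes and satisfies
\[
n\le\frac{q^2}{(\log q)^{k/26}}.
\]
\end{theorem}

The two largest permitted values of $k$ give the following.

\begin{corollary}\label{cor:mu}
For $q$ sufficiently large, the M\"obius function takes both of the values $\pm1$ in every reduced class mod $q$ below $q^2\exp(-(\log q)^{1/1000})$.
\end{corollary}

Behind Theorem \ref{thm:main} lies an asymptotic formula, Theorem \ref{thm:equi}, in which the three large factors run over arbitrary sets. I have not optimized the constants. The method needs $n$ to have several small prime factors, so it proves nothing about the least prime in a progression.

\subsection{Earlier work}
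Sieves go below $q^2$ if the parity of the number of prime factors is left open: Heath-Brown \cite{HB} found an integer $\ll q^{1.965}$ with at most two prime factors in each reduced class. When the parity is prescribed, I know of no published bound below $q^2$ that holds for every $q$. Klurman, Mangerel and Ter\"av\"ainen \cite{KMT} reached $q^{2+\varepsilon}$ for products of exactly three primes, for smooth moduli and most prime moduli. For sign changes of the Liouville function, Ford and Radziwi\l\l\ \cite{FR} reached $q^{5/2+\varepsilon}$ for prime $q$. Matom\"aki and Ter\"av\"ainen \cite{MT} reached $q^{2+\varepsilon}$ for all $q$, and for the M\"obius function as well.

\subsection{The method and its sources}
The only recent theorem that we use is OpenAI's \cite{O1}: no Dirichlet $L$-function vanishes in $\operatorname{Re}s>7/8$. By the explicit formula, if $\chi$ is non-principal with modulus at most $q^5$, and $2\le T\le q$, then
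\begin{equation}\label{eq:qrh}
\sum_{p\le T}\chi(p)p^{-it}\ll T^{7/8}\log^2\big(q(|t|+2)\big).
\end{equation}

Section 2 applies Linnik's dispersion method. The resulting correlations carry a phase $e(c\overline w/q)$, which we write as a quotient of two values of a Dirichlet character, in the spirit of Postnikov's formula. What remains is a bilinear estimate with a shift comparable to the length of the sum, Proposition \ref{prop:II}.

An estimate of that type with shift $1$ was proved by OpenAI \cite[\S3]{O2}, following the work of Helfgott and Radziwi\l\l\ \cite{HR} and Pilatte \cite{Pi}; see also \cite{LWW,Li}. From \cite{O2} I take the determinant equation, the padding by auxiliary primes, and the two Diophantine conditions on the states in Section 4. The treatment of the major arcs follows Matom\"aki and Radziwi\l\l\ \cite{MR}. In place of the analysis of closed walks in \cite{O2}, we leave one prime unpadded. The graph then becomes a random submatrix, to which an argument like that of Rudelson and Vershynin \cite{RV} applies. Proposition \ref{prop:II} is proved here in full.

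Throughout, $q$ is large, $L=\log q$, $e(\theta)=e^{2\pi i\theta}$, and implied constants are absolute.

\section{Products of primes in a residue class}

\subsection{An asymptotic formula}
Let $\varrho=2^{1/10}$, and write $n\sim N$ for $N<n\le\varrho N$. For an integer $J$ with $3\le J\le L^{1/1000}$, put
\[
R=L^{J/25},\quad P=\exp(L^{1/500}),\quad H=\exp(L^{1/10}),\quad U=\exp(L^{1/5}),\quad Z=\exp(L^{9/20}).
\]
We will often use that
\[
L^J=P^{o(1)},\qquad P^J=H^{o(1)},\qquad H=U^{o(1)},\qquad U=Z^{o(1)},\qquad Z^{\log Z}=q^{o(1)}.
\]
Primes dividing $q$ are omitted from all the sets below. Let $\cU$ be the set of primes $u\sim U$. For $1\le i\le J$ let $\cP_i$ be the set of primes in $(\varrho^{(i-1)/J}P,\varrho^{i/J}P]$. Let $\cB$ be the set of products of one prime from each $\cP_i$. Then $b\sim Y$ for all $b\in\cB$, where $Y=\prod_i\varrho^{(i-1)/J}P$. Put
\[
\cK=\{ub:u\in\cU,\ b\in\cB\},\quad K=UY,\quad W=\frac{qR}2,\quad V=\frac q{R^2},\quad M=RKq^{1/4},\quad N=\frac WM.
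\]
Note that $VW=q^2/2R$.

\begin{theorem}\label{thm:equi}
Let $\mathcal A_1$ and $\mathcal A_2$ be any sets of primes $p_1\sim q^{1/4}$ and $p_2\sim N$ not dividing $q$, and let
\[
\cW=\{\ell\kappa p_1p_2:\ \ell\sim R\text{ prime},\ \ell\nmid q,\ \kappa\in\cK,\ p_1\in\mathcal A_1,\ p_2\in\mathcal A_2\}.
\]
Let $\cV$ be any set of integers in $[1,V]$ coprime to $q$. Then, for every $(a,q)=1$,
\[
\#\{(v,w)\in\cV\times\cW:\ vw\equiv a\ (\mathrm{mod}\ q)\}=\frac{|\cV||\cW|}{\phi(q)}+O\Big(\frac{VW}q\,L^{2-J/200}\Big).
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $J=k-5$, take $\mathcal A_1,\mathcal A_2$ as large as possible, and let $\cV$ be the set of primes $v\sim V/\varrho$ not dividing $q$. The prime number theorem gives $|\cP_i|\gg PL^{-3/1000}$, so $|\cB|\ge YL^{-J/250}$. The main term is therefore $\gg(VW/q)L^{-5-J/250}$, which exceeds the error term since $J\ge9995$. Each $vw$ is a product of $J+5$ distinct primes, and $vw\le\sqrt2\,VW<q^2/R\le q^2L^{-k/26}$.
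\end{proof}

\subsection{Dispersion}
Theorem \ref{thm:equi} rests on the following estimate, which is proved in Sections 3--5.

\begin{proposition}\label{prop:II}
Let $s\le W/2$ be a positive multiple of $q$. Let $\alpha$ be supported on $(M,2M]$ and $\beta$ on the primes in $(N,2N]$, both bounded by $1$ and supported on integers coprime to $s$. Put $G=\alpha*\beta$. Let $\psi$ be a character mod $s^2$ such that $\psi\chi$ is non-principal for every $\nu\le H$ and every character $\chi$ mod $s\nu$. Then
\[
S:=\sum_{z\in\Z}\Big|\sum_{\kappa\in\cK}\overline{\psi(\kappa)}\,G(\kappa z+s)\Big|\ll WL^{1/4-J/10}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:equi}, assuming Proposition \ref{prop:II}]
We have $\cW\subset(W,\sqrt2\,W]$, and each $w\in\cW$ has just one representation as $\ell\kappa p_1p_2$. For $(y,q)=1$ let
\[
E(y)=\#\{w\in\cW:w\equiv y\ (\mathrm{mod}\ q)\}-\delta,\qquad \delta=\frac{|\cW|}{\phi(q)}\ll RL.
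\]
The error term in the theorem is $\sum_{v\in\cV}E(a\overline v)$. Apply Cauchy's inequality, majorize $[1,V]$ by a non-negative function whose Fourier transform is $O(V)$ and supported in $[-1/V,1/V]$, and use Poisson summation. This gives
\begin{equation}\label{eq:disp}
\Big|\sum_{v\in\cV}E(a\overline v)\Big|^2\ll\frac{V^2}q\sum_{|c|\le R^2}|C(c)|,\qquad C(c)=\sum_{\substack{y\bmod q\\(y,q)=1}}E(y)^2e\Big(\frac{ca\overline y}q\Big).
\end{equation}

\emph{The term $c=0$.} The integers $\kappa p_1p_2$ are distinct and less than $q$. By \eqref{eq:qrh} and orthogonality,
\begin{equation}\label{eq:c0}
C(0)=\frac1{\phi(q)}\sum_{\chi\ne\chi_0}\Big|\sum_\ell\chi(\ell)\Big|^2\Big|\sum_{\kappa,p_1,p_2}\chi(\kappa p_1p_2)\Big|^2\ll qR^{7/4}L^4=qR^2L^{4-J/100}.
\end{equation}

\emph{The terms $c\ne0$.} Expand the square. The Ramanujan sum that multiplies $\delta^2$ is at most $|c|$ in absolute value, so
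\begin{equation}\label{eq:expand}
C(c)=2\sum_{\substack{0<s\le W/2\\q\mid s}}\ \sum_{w,\,w+s\in\cW}e\Big(\frac{ca\overline w}q\Big)+(1-2\delta)\sum_{w\in\cW}e\Big(\frac{ca\overline w}q\Big)+O(\delta^2R^2).
\end{equation}
In the second sum write $w=uz$ with $u\in\cU$. By Cauchy's inequality, its square is at most
\[
\frac{2W}U\sum_{u,u'\in\cU}\Big|\sum_{\substack{z\le2W/U\\(z,q)=1}}e\Big(\frac{ca(\overline u-\overline{u'})\overline z}q\Big)\Big|
\]
in absolute value. If $u\ne u'$ then $(c(u-u'),q)=q^{o(1)}$, so completion and Weil's bound show that the inner sum is at most $q^{1/2+o(1)}$. Hence the second sum in \eqref{eq:expand} is $\ll WU^{-1/2}$.

Now fix $s$. Since $s/q<R$, every $w\in\cW$ is coprime to $s$. As $(1+st)(1+st')\equiv1+s(t+t')\pmod{s^2}$ and $q\mid s$, the map $1+st\mapsto e(cat/q)$ is a character of a subgroup of $(\Z/s^2\Z)^*$. Extend it to a character $\psi$ mod $s^2$. Then
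\[
e\Big(\frac{ca\overline w}q\Big)=\psi(w+s)\overline{\psi(w)}\qquad\text{whenever }(w,s)=1.
\]
If $\nu\le H$ and $\chi$ is a character mod $s\nu$, then $\psi\chi(1+s\nu)=e(ca\nu/q)\ne1$, because $0<|c|\nu<q$. So $\psi$ satisfies the hypothesis of Proposition \ref{prop:II}. Also $G=\psi\cdot1_{\cW}$ is a convolution of the required kind, with $\alpha$ supported on the products $\ell\kappa p_1$. Writing $w=\kappa z$, we see that the inner sum in the first term of \eqref{eq:expand} is at most $S$ in absolute value.

There are fewer than $R$ values of $s$, so $C(c)\ll qR^2L^{1/4-J/10}$. The sum over $0<|c|\le R^2$ is $\ll qR^2L^{1/4-J/50}$. With \eqref{eq:c0}, this bounds \eqref{eq:disp} by $V^2R^2L^{4-J/100}$, and the theorem follows.
\end{proof}

\section{Major and minor arcs}

We begin the proof of Proposition \ref{prop:II}. Put
\[
r=\lfloor L^{2/5}\rfloor,\qquad\Delta=r^J\asymp L^{2J/5}.
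\]
We must show that $S^2\ll W^2(L/\Delta)^{1/2}$. Note that $s$ is coprime to every $\kappa\in\cK$, and that $G$ is supported on $(W,4W]$. Also $|G|\le1$, since $\beta$ is supported on primes exceeding $2M$.

For a function $g$ on $\Z$, extended by zero to non-integers, let
\[
B(g)=\sum_{\substack{\kappa,\kappa'\in\cK\\(\kappa,\kappa')=1}}\psi(\kappa)\overline{\psi(\kappa')}\sum_{y,y'}G(y)\overline{G(y')}\;g\Big(\frac{\kappa(y-s)-\kappa'(y'-s)}s\Big).
\]
For coprime $\kappa,\kappa'$, the argument of $g$ vanishes exactly when $y=\kappa'z+s$ and $y'=\kappa z+s$ for some integer $z$. There are $O(K^2J/P)$ pairs $\kappa,\kappa'$ that are not coprime, and only $|z|\ll W/K$ contribute to $S$. So Cauchy's inequality gives
\begin{equation}\label{eq:cauchy}
S^2\ll\frac WK\,|B(1_{\{0\}})|+\frac{W^2J}P.
\end{equation}

Let $K_0=\lfloor K/H^2\rfloor$, and write $1_{\{0\}}=g_1+g_2$, where
\[
g_1(n)=\frac1{K_0}\Big(1-\frac{|n|}{K_0}\Big)_+\sum_{\nu\le H}\ \sum_{\substack{j\bmod\nu\\(j,\nu)=1}}e\Big(\frac{jn}\nu\Big).
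\]
Both functions are real, even and supported on $|n|\le K_0$. Moreover $g_1\ll H^4/K$ and $|g_2|\le1$. The Fourier series $\widehat g_1$ is a sum of Fej\'er kernels $(\sin\pi K_0\theta/K_0\sin\pi\theta)^2$, translated to the $H^{-2}$-spaced points $j/\nu$. Hence $\widehat g_2\ll1$ everywhere, and
\begin{equation}\label{eq:ghat}
\widehat g_2(\theta)\ll H^{-2}\qquad\text{if }|\theta-j/\nu|\le H/K\text{ for some fraction with }\nu\le H.
\end{equation}

By \eqref{eq:cauchy}, Proposition \ref{prop:II} follows from the next two statements.

\begin{lemma}\label{lem:major}
$B(g_1)\ll KWU^{-1/5}$.
\end{lemma}

\begin{proposition}\label{prop:minor}
$B(g_2)\ll KW(L/\Delta)^{1/2}$.
\end{proposition}

\begin{proof}[Proof of Lemma \ref{lem:major}]
Write $\kappa=ub$ and $\kappa'=u'b'$, and fix coprime $b,b'$. First add in the terms with $u=u'$. In these, $u$ and $y$ confine $y'$ to one class mod $s$ and to an interval of length $O(s)$. Summed over all $b,b'$, they contribute $\ll Y^2UWH^4/K$, which is acceptable.

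Now fix $j/\nu$, let $W_0=sK_0$, and put $a_n=\sum_{ub(y-s)=n}\psi(u)G(y)$. This is supported on $n\asymp KW$, because $s\le W/2$. The quantity $(W_0-|n-n'|)_+$ is the measure of the set of $\xi$ with $n,n'\in(\xi,\xi+W_0]$. So, by Cauchy's inequality, the contribution of $b,b',j/\nu$ is at most $\nu s\max_bI_b$, where
\[
I_b=\sum_{c\bmod s\nu}\frac1{W_0^2}\int\Big|\sum_{\substack{\xi<n\le\xi+W_0\\n\equiv c}}a_n\Big|^2d\xi
\ll\frac1{KW}\int\sum_{c\bmod s\nu}\Big|\sum_{n\equiv c}a_nn^{-it}\Big|^2\min\Big(1,\frac{T^2}{t^2}\Big)dt
\]
and $T=KW/W_0\asymp WH^2/s$. The inequality is the usual Parseval bound for short sums; see the proof of \cite[Lemma 14]{MR}.

The vector $(\sum_{n\equiv c}a_nn^{-it})_c$ is obtained from the vector $(\sum_{y-s\equiv c}G(y)(y-s)^{-it})_c$ by applying $\sum_u\psi(u)(ub)^{-it}\pi_{ub}$, where $\pi_m$ permutes $\Z/s\nu\Z$ by multiplication by $m$. The $\pi_m$ form a unitary representation of $(\Z/s\nu\Z)^*$. So this operator has norm at most
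\[
\max_{\chi\bmod s\nu}\Big|\sum_{u\in\cU}\psi\chi(u)u^{-it}\Big|\ll U^{7/8}\log^2\big(q(|t|+2)\big),
\]
by \eqref{eq:qrh} and the hypothesis on $\psi$. The mean value theorem for Dirichlet polynomials, applied in each class, gives
\[
\int_{-T'}^{T'}\sum_{c\bmod s\nu}\Big|\sum_{y-s\equiv c}G(y)(y-s)^{-it}\Big|^2dt\ll\Big(T'+\frac Ws\Big)W.
\]
Summing over dyadic $T'\ge T$, we get $I_b\ll TU^{7/4}L^4/K$. There are at most $Y^2H^2$ choices of $b,b',j/\nu$, so the total is $\ll KWH^5L^4U^{-1/4}$.
\end{proof}

\section{Lattice points}

In this section we reduce Proposition \ref{prop:minor} to a bound for the norm of a matrix. We will use the following fact more than once: a symmetric convex region whose area is $\gamma$ times the covolume of a planar lattice contains $O(1+\gamma)$ primitive lattice points.

\subsection{Padding}
Let $\cD$ be the set of products of $r$ distinct primes from each $\cP_i$. Then $D=Z^{o(1)}$ for $D\in\cD$. Call $D,D'\in\cD$ \emph{adjacent} if $d=(D,D')$ has exactly $r-1$ primes from each $\cP_i$. Each $D$ has $\Delta$ divisors in $\cB$, and at most $\Delta Y$ neighbours. Each coprime pair $b,b'\in\cB$ arises as $D/d,D'/d$ from exactly
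\[
\mathcal N=\prod_i\binom{|\cP_i|-2}{r-1}
\]
adjacent pairs, and
\begin{equation}\label{eq:ratio}
\frac{|\cD|}{\mathcal N}=\prod_i\frac{|\cP_i|(|\cP_i|-1)}{r(|\cP_i|-r)}\ll\frac Y\Delta.
\end{equation}

A \emph{state} is a triple $\sigma=(\xx,D,u)$ with $D\in\cD$, $u\in\cU$ and $\xx=(Dum,n)$, where $\alpha_m\beta_n\ne0$. The vector $\xx$ is primitive, since $n$ is a prime exceeding $Dum$. There are $O(\Sigma)$ states, where $\Sigma=|\cD|UW$. Put $\Phi(\sigma)=\psi(Du)\alpha_m\overline{\beta_n}$. If $D,D'$ are adjacent and $u\ne u'$, put
\[
T(\sigma,\sigma')=g_2\Big(\frac{\det(\xx,\xx')/s-(Du-D'u')}d\Big),\qquad d=(D,D'),
\]
and otherwise put $T(\sigma,\sigma')=0$. With $\kappa=Du/d$ and $\kappa'=D'u'/d$ we have $\det(\xx,\xx')=d(\kappa mn'-\kappa'm'n)$. Taking $y=mn'$ and $y'=m'n$ in $B(g_2)$, we obtain the identity
\[
\mathcal N\,B(g_2)=\sum_{\sigma,\sigma'}\Phi(\sigma)\overline{\Phi(\sigma')}\,T(\sigma,\sigma').
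\]
By \eqref{eq:ratio}, it suffices to prove that
\begin{equation}\label{eq:goal}
\sum_{\sigma,\sigma'}\Phi(\sigma)\overline{\Phi(\sigma')}\,T(\sigma,\sigma')\ll\Sigma\,(L\Delta)^{1/2}.
\end{equation}

For primitive $\xx$ let $\Gamma_\xx=\{\ee\in\Z^2:s\mid\det(\xx,\ee)\}$. This lattice has index $s$, and on it $[\ee,\ee']:=\det(\ee,\ee')/s$ is an integer. If $\xx'\in\Gamma_\xx$ is primitive in $\Z^2$, then $\Gamma_{\xx'}=\Gamma_\xx$.

\subsection{Discarding bad states}

\begin{lemma}\label{lem:row}
For each state $\sigma$ we have $\sum_{\sigma'}|T(\sigma,\sigma')|\le U^{1/2+o(1)}$.
\end{lemma}

\begin{proof}
Fix one of the $\Delta$ possible values of $d$. This fixes $\kappa$ and $\vv=(\kappa m,n)$. The state $\sigma'$ is then determined by $\kappa'$ and $\vv'=(\kappa'm',n')\in\Gamma_\vv$, and the entry is $g_2([\vv,\vv']-\kappa+\kappa')$.

For a given $\kappa'$, the primitive vector $(m',n')$ lies in a lattice of index $s$. It also lies in the region $|m'|\le2M$, $|\kappa mn'-\kappa'm'n|\ll sK$, which has area $O(s)$. So it has $O(1)$ possible values, and $g_1$ contributes $O(H^4)$ in all.

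It remains to count the $\kappa'$ for which $[\vv,\vv']=\kappa-\kappa'$ has a solution. By Minkowski's theorem there is a non-zero $\ee\in\Gamma_\vv$ with $|[\vv,\ee]|\le\sqrt K$ and $|e_1|\le\kappa m/\sqrt K$. Here $[\vv,\ee]\ne0$, as $\ee$ is not a multiple of $\vv$. The identity
\[
[\vv,\vv']\,e_1+[\vv',\ee]\,\kappa m+[\ee,\vv]\,\kappa'm'=0
\]
shows that $j=[\vv',\ee]$ is $O(\sqrt K)$. Since $(\kappa,\kappa')=1$, it also shows that $\kappa'\mid e_1+jm$. If $e_1+jm=0$, then $m$ divides $\det(\vv,\ee)=s[\vv,\ee]$, which is impossible because $(m,s)=1$ and $m>\sqrt K$. So $0<|e_1+jm|<q$, and this integer has at most $L^{J+1}$ divisors in $\cK$. Hence there are $O(\sqrt KL^{J+1})$ values of $\kappa'$.
\end{proof}

For $D\in\cD$ let
\[
\cS(D)=\{tD/b:\ 0<|t|\le U^{1/10},\ b\in\cB,\ b\mid D\}\ \cup\ \{D'-D'':\ D'\ne D''\text{ both adjacent to }D\},
\]
where $t$ runs over integers. This is a set of at most $U^{1/10+o(1)}$ non-zero integers in $[-Z,Z]$. Call a state \emph{bad} if there is $\ee\in\Gamma_\xx$ with
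\[
[\xx,\ee]\in\cS(D)\qquad\text{and}\qquad|e_1|\le U^{-9/10}x_1.
\]
In that case $\|ts\overline n/x_1\|\le U^{-9/10}$ for some $t\in\cS(D)$, where $\overline n$ is the inverse of $n$ mod $x_1=Dum$.

Fix $D,u,m,t$. Since $(s,x_1)=1$, the last condition allows $O(U^{-9/10}x_1+|t|)=O(U^{-9/10}x_1)$ classes for $n$ mod $x_1$. As $N>x_1$, it allows $O(U^{-9/10}N)$ values of $n$. So there are at most $\Sigma U^{-4/5+o(1)}$ bad states. By Lemma \ref{lem:row} and the symmetry of $T$, they contribute at most $\Sigma U^{-3/10+o(1)}$ to \eqref{eq:goal}. We discard them.

\subsection{Local coordinates}
Split \eqref{eq:goal} according to the range $D_0<d\le2D_0$, where $D_0$ is a power of $2$. There are at most $L$ such ranges. In each, only states with $X<x_1\le8X$ occur, where $X=D_0KM$. So a given state occurs for $O(1)$ values of $D_0$. Fix $D_0$, and note that $M\le X\le ZM$.

For $\ff\in\mathcal F:=[X,8X]\times[0,8X]$, a \emph{vertex} is a triple $(\zz,D,u)$ with $D\in\cD$ and $u\in\cU$ such that
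\begin{enumerate}
\item[(a)] $\zz\in\Z^2$ is primitive, $|\zz|\le Z^2$ and $X<\ff\cdot\zz\le8X$;
\item[(b)] no $\ee\in\Z^2$ satisfies both $\det(\zz,\ee)\in\cS(D)$ and $|\ff\cdot\ee|\le U^{-9/10}\,\ff\cdot\zz$.
\end{enumerate}
There are at most $Z^5$ vertices. Consider the real symmetric matrix indexed by the vertices whose entry is
\begin{equation}\label{eq:entry}
g_2\Big(\frac{\det(\zz,\zz')-(Du-D'u')}d\Big)
\end{equation}
if $u\ne u'$ and $D,D'$ are adjacent with $d=(D,D')\in(D_0,2D_0]$, and is zero otherwise.

For integral $\ff$, say that a prime $p$ \emph{hits} $\zz$ if $p\mid\ff\cdot\zz$ and $\ff\not\equiv\mathbf0\pmod p$. Let $T_\ff$ be the restriction of the matrix \eqref{eq:entry} to the vertices for which every prime factor of $Du$ hits $\zz$.

\begin{proposition}\label{prop:local}
We have $\|T_\ff\|\le(L\Delta)^{1/2}$ for all but $O(X^2Z^{-20})$ integer points $\ff\in\mathcal F$.
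\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:minor}, assuming Proposition \ref{prop:local}]
If $T(\sigma,\sigma')\ne0$, then $\Gamma_\xx=\Gamma_{\xx'}$ and $|[\xx,\xx']|\le Z$. So the slopes $x_2/x_1$ and $x_2'/x_1'$ differ by at most $sZ/X^2$. Cut the real line into intervals of this length. A \emph{window} is the set of states with a given lattice $\Gamma_\xx$ and with slope in one of two given consecutive intervals. Each state lies in two windows. Our sum breaks into pieces, three for each window, and each piece is at most the norm of $T$ on the window times the number of states in it.

In a non-empty window choose one of its vectors $\xx_0$. Complete it to a basis $\xx_0,\xx^*$ of $\Gamma_{\xx_0}$ with $[\xx_0,\xx^*]=1$ and $0\le x_1^*<x_{0,1}$, and put $\ff=(x_{0,1},x_1^*)$. Then
\[
f_1x_2^*-f_2x_{0,2}=s.
\]
Since $(f_1,s)=1$, the vector $\ff$ is primitive, and it determines $x_{0,2}$ mod $f_1$. So each $\ff$ arises from $O(N/X)$ windows.

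Write each $\xx$ in the window as $z_1\xx_0+z_2\xx^*$. Then $x_1=\ff\cdot\zz$ and $[\xx,\xx']=\det(\zz,\zz')$. Also $z_2=[\xx_0,\xx]\ll Z$, and hence $z_1\ll Z$. Condition (b) holds because the state is not bad. Therefore $T$ on the window is a principal submatrix of $T_\ff$.

The windows with $\|T_\ff\|\le(L\Delta)^{1/2}$ contribute $O(\Sigma(L\Delta)^{1/2})$ to \eqref{eq:goal}, summed over all $D_0$. Any other window contributes $O(Z^{10})$. Together these contribute $\ll L\cdot X^2Z^{-20}\cdot(N/X)\cdot Z^{10}\le W\le\Sigma$.
\end{proof}

\section{Proof of Proposition \ref{prop:local}}

\subsection{Random submatrices}
The matrix Chernoff inequality \cite[Theorem 1.1]{Tr} concerns independent positive semidefinite $n\times n$ matrices $Q_i$ with $\|Q_i\|\le\rho$. If $\mu=\|\sum\E Q_i\|$, it gives $\mathbb P(\|\sum Q_i\|\ge t)\le n(e\mu/t)^{t/\rho}$ for $t\ge e\mu$. Integrating this tail bound,
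\begin{equation}\label{eq:chernoff}
\Big(\E\Big\|\sum Q_i\Big\|^\lambda\Big)^{1/\lambda}\ll\mu+\lambda\rho\qquad\text{for }\lambda\ge\max(1,\log n).
\end{equation}

\begin{lemma}\label{lem:random}
Let $A$ be a real symmetric $n\times n$ matrix. Suppose that its index set is partitioned into families, that each family is partitioned into classes, and that all entries within a family vanish. From each family choose at most one class, independently, each class having probability at most $1/U$. Let $\Pi_C$ be the coordinate projection onto a class $C$, and $\Pi$ the projection onto the union of the chosen classes. Then, for $\lambda\ge\max(1,\log n)$,
\[
\big(\E\|\Pi A\Pi\|^{2\lambda}\big)^{1/\lambda}\ll\frac{\|A\|^2}{U^2}+\frac\lambda U\max_C\|A\Pi_C\|^2+\lambda^2\max_{C,C'}\|\Pi_{C'}A\Pi_C\|^2.
\]
\end{lemma}

\begin{proof}
Colour the families $1$ or $2$ at random, and write $\Pi=\Pi_1+\Pi_2$ accordingly. Then $\Pi A\Pi$ is the average of $4\Pi_1A\Pi_2$ over the colourings. So it suffices to bound $\Pi_1A\Pi_2$ for a fixed colouring, and then $\Pi_1$ and $\Pi_2$ are independent.

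For any fixed matrix $B$ with at most $n$ rows, $B\Pi_iB^*$ is a sum of independent positive semidefinite matrices, one for each family. So \eqref{eq:chernoff} gives
\[
\big(\E\|B\Pi_i\|^{2\lambda}\big)^{1/\lambda}\ll\frac{\|B\|^2}U+\lambda\max_C\|B\Pi_C\|^2.
\]
Apply this with $i=2$ and $B=\Pi_1A$, conditionally on $\Pi_1$. Then apply it with $i=1$ to $B=A$ and to each $B=\Pi_CA$. Moving the maximum over $C$ outside the expectation costs a factor $n^{1/\lambda}\le e$.
\end{proof}

\subsection{Three norms}
For now we separate the size of $\ff$ from its residues. Fix $\ff\in\mathcal F$, and use it to define the vertices. For each prime $p$ in $\bigcup\cP_i$ fix an \emph{arbitrary} residue vector mod $p$, and use it in place of $\ff$ to decide which vectors $p$ hits. The vectors hit by $p$ all lie on one line through the origin mod $p$.

Let $A$ be the restriction of \eqref{eq:entry} to the vertices for which every prime factor of $D$ hits $\zz$. A \emph{family} consists of those with a given $u$. A \emph{class} consists of those with a given $u$ and with $\zz$ on a given line through the origin mod $u$.

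Let $(\zz,D,u)$ be a vertex, and let $d=D/b$ with $b\in\cB$ and $b\mid D$. Put
\[
\Lambda=\{\ee\in\Z^2:d\mid\det(\zz,\ee)\},\qquad\Omega=\{\ee\in\mathbf R^2:|\det(\zz,\ee)|\le dK,\ |\ff\cdot\ee|\le\ff\cdot\zz\}.
\]
The lattice $\Lambda$ has covolume $d$, and $\Omega$ has area $4dK$.

\begin{lemma}\label{lem:box}
There are $K_1,K_2\gg U^{1/10}$ with $K_1K_2\asymp K$, and a basis of $\Lambda$, such that for every $\gamma>0$ the points of $\Lambda\cap\gamma\Omega$ have coordinates $y_1\ll\gamma K_1$ and $y_2\ll\gamma K_2$.
\end{lemma}

\begin{proof}
Let $1/K_1\le1/K_2$ be the successive minima, and take a reduced basis. By Minkowski's second theorem we need only show that $K_1\le KU^{-1/10}$. Otherwise some non-zero $\ee$ has $\det(\zz,\ee)=td$ with $|t|\le U^{1/10}$, and $|\ff\cdot\ee|\le U^{-9/10}\ff\cdot\zz$. By (b) we have $t=0$. Then $\ee$ is a non-zero integer multiple of $\zz$, contradicting $|\ff\cdot\ee|<\ff\cdot\zz$.
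\end{proof}

\begin{lemma}\label{lem:norms}
We have $\|A\|\ll U$, $\ \|A\Pi_C\|^2\ll\Delta U$ and $\|\Pi_{C'}A\Pi_C\|\ll1$ for all classes $C,C'$.
\end{lemma}

\begin{proof}
\emph{The first bound.} Fix adjacent $D=db$ and $D'=db'$. We show that the corresponding block of $A$ has norm $O(K/H)$. Summing over neighbours then gives $\|A\|\ll\Delta YK/H\le U$. We may include the entries with $u=u'$, since deleting diagonal blocks at most doubles a norm.

We have
\[
\det(\zz,\zz')=\frac{(\ff\cdot\zz)(\ff\cdot\zz')}{f_1}\Big(\frac{z_2'}{\ff\cdot\zz'}-\frac{z_2}{\ff\cdot\zz}\Big),
\]
and a non-zero entry has $\det(\zz,\zz')\ll dK$. Group the rows and columns by placing $z_2/(\ff\cdot\zz)$ in intervals whose length is a large constant times $dK/X$. The block is then block tridiagonal, so it suffices to bound one piece of it.

Define $\Lambda$ and $\Omega$ using any row of this piece. The vectors of all its rows and columns lie in $\Lambda$, since the primes dividing $d$ hit all of them. They also lie in $O(1)\Omega$. In the coordinates of Lemma \ref{lem:box}, with a suitable orientation, $\det(\zz,\zz')/d=y_1y_2'-y_2y_1'$. So the entries are
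\[
\int_0^1\widehat g_2(\theta)\,e\big(\theta(y_1y_2'-y_2y_1')\big)\,e(-\theta ub)\,e(\theta u'b')\,d\theta.
\]
Let $F_\theta$ be the matrix $e(\theta(y_1y_2'-y_2y_1'))$ with $y_i,y_i'\ll K_i$. By Cauchy's inequality and Parseval's identity in $u$ and $u'$, our piece has norm at most $\sup_\theta|\widehat g_2(\theta)|\,\|F_\theta\|$.

Choose a reduced fraction with $\nu\le K/H$ and $|\theta-j/\nu|\le H/\nu K$. If $\nu\le H$, use \eqref{eq:ghat} and the trivial bound $\|F_\theta\|\ll K$. Suppose that $\nu>H$. The matrix $F_\theta$ is the tensor product of the matrix $e(\theta y_1y_2')$ with its adjoint, so its norm is the square of the norm of that matrix. On any interval of length $\nu/2$, the points $\theta y_2'$ are $1/2\nu$-spaced mod $1$. The large sieve therefore gives
\[
\|F_\theta\|\ll(K_1+\nu)(1+K_2/\nu)\ll K/H.
\]

\emph{The other two bounds.} Write $A=A_0-A_1$, according to $g_2=1_{\{0\}}-g_1$. We use Schur's test: the squared norm of a matrix is at most its largest absolute row sum times its largest absolute column sum. By symmetry, it suffices to prove the following for each row $(\zz,D,u)$.
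\begin{enumerate}
\item[(i)] $A_0$ has at most one non-zero entry in each class.
\item[(ii)] $A_0$ has $O(\Delta U)$ non-zero entries in all.
\item[(iii)] The absolute values of the entries of $A_1$ sum to at most $U^{-1+o(1)}$ in each class, and to at most $U^{1+o(1)}$ in all.
\end{enumerate}

For (i), suppose that $(\zz',D',u')$ and $(\zz'',D'',u')$ lie in one class, with
\[
\det(\zz,\zz')=Du-D'u',\qquad\det(\zz,\zz'')=Du-D''u'.
\]
These determinants are congruent and non-zero mod $u'$, and $\zz',\zz''$ lie on one line mod $u'$. So $\zz''=\zz'+u'\ee$ with $\ee\in\Z^2$. Now $\det(\zz,\ee)=D'-D''$ and $|\ff\cdot\ee|\le8X/U$. By (b) we have $D'=D''$. Then $\ee$ is a multiple of $\zz$, and so $\ee=\mathbf0$.

For (ii), fix one of the at most $\Delta Y$ neighbours $D'=db'$. A non-zero entry has $\det(\zz,\zz')\equiv Du\pmod{b'}$, and $Du$ is coprime to $b'$. Also $\zz'$ lies on a fixed line modulo each prime factor of $b'$. Together these conditions determine $\zz'$ mod $b'$. Thus any two entries $(\zz',u')$ and $(\zz'',u'')$ satisfy $\zz''=\zz'+b'\ee$, where
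\[
\det(\zz,\ee)=d(u'-u''),\qquad|\ff\cdot\ee|\le8X/Y.
\]
So $\ee\in\Lambda\cap(8/Y)\Omega$. By Lemma \ref{lem:box} there are $\ll(1+K_1/Y)(1+K_2/Y)\ll U/Y$ such $\ee$. Since $\zz''$ determines $u''$, this proves (ii).

For (iii), fix $D'$ and $u'$. The entries are $O(H^4/K)$, and $\zz'$ lies in $\Lambda\cap O(1)\Omega$, which has $O(K)$ points. In a given class, $\zz'$ is a primitive point of a sublattice of $\Lambda$ of index $u'$, which leaves $O(Y)$ points. So the sum over a class is $O(\Delta Y^2H^4/K)$, and the whole sum is $O(\Delta YUH^4)$.
\end{proof}

\subsection{Conclusion}
Let $\lambda=\lceil5\log Z\rceil$. First fix the set of vertices, and choose the residue vectors modulo all the primes of $\cU\cup\bigcup\cP_i$ independently and uniformly. Condition on those for $\bigcup\cP_i$. Each $u\in\cU$ then selects at most one class from its family, each with probability $(u-1)/u^2\le1/U$. The analogue of $T_\ff$ in this model is $\Pi A\Pi$. By Lemmas \ref{lem:random} and \ref{lem:norms}, for some absolute constant $C_0$,
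\begin{equation}\label{eq:model}
\E\operatorname{tr}(\Pi A\Pi)^{2\lambda}\le Z^5(C_0\lambda^2\Delta)^\lambda.
\end{equation}

We now return to the true residues. Cut $\mathcal F$ into rectangles with sides $\asymp\sqrt M$. The identity $f_1\det(\zz,\ee)=(\ff\cdot\zz)e_2-(\ff\cdot\ee)z_2$ shows that any $\ee$ violating (b) has $e_2\ll Z^2$, and then also $e_1\ll Z^2$. So the set of vertices is determined by the position of $\ff$ relative to $O(Z^{10})$ lines. The rectangles meeting these lines contain $\ll Z^{10}X\sqrt M\le X^2Z^{-20}$ integer points, which we count as exceptional.

On any other rectangle the set of vertices is constant. There $\operatorname{tr}T_\ff^{2\lambda}$ is a sum over at most $Z^{10\lambda}$ closed walks. Each term is a constant of absolute value at most $1$, times the indicator of a condition on $\ff$ modulo an integer not exceeding $Z^{2\lambda}$. By the Chinese remainder theorem, the average of $\operatorname{tr}T_\ff^{2\lambda}$ over the rectangle differs from the left side of \eqref{eq:model} by $O(Z^{12\lambda}M^{-1/2})=o(1)$.

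Finally $\lambda^2\ll L^{9/10}$. By Markov's inequality, the proportion of $\ff$ in the rectangle with $\|T_\ff\|^2>L\Delta$ is
\[
\ll Z^5\big(C_0\lambda^2/L\big)^\lambda\le Z^{-20}.
\]
This proves Proposition \ref{prop:local}, and with it Propositions \ref{prop:minor} and \ref{prop:II} and Theorems \ref{thm:equi} and \ref{thm:main}. \qed

\end{document}
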